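# Fair, Efficient and Stable Course Allocation with Exact Capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budish showed that course seats can be allocated in a way that is Pareto optimal and envy-free up to one course (EF1), provided the capacities may be adjusted. For additive valuations, both properties are known to be attainable without adjustment when bundles are unconstrained or only required to be balanced. These results do not cover students who can take a limited number of courses and at most one seat in each. We prove that in this model an EF1 and fractionally Pareto optimal allocation always exists and exceeds no capacity. When courses rank students, possibly with ties, the allocation can be chosen stable, with fairness and efficiency holding subject to the rankings. We also prove that every additive chore division problem has a balanced allocation that is EF1 and fractionally Pareto optimal, answering a question of Cookson, Shah and Verma. Both results follow from one theorem on matching games in which each student's utility for money is endogenous.

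## 1 Introduction

### 1.1 Literature review

The *course allocation problem* asks how to distribute seats among students without using money. Each course has a capacity. Each student has a quota of courses and can use only one seat in each. The standard fairness requirement is *envy-freeness up to one course* (EF1): any envy of another student's schedule disappears once one course is removed from it. Serial dictatorships are efficient but violate EF1, while drafts satisfy EF1 but can be Pareto dominated (see Budish and Cantillon, 2012).

Budish (2011) obtained both properties, for arbitrary preferences, through an approximate competitive equilibrium. His market clears only approximately, so the outcome is feasible and efficient for capacities that may differ from the true ones. Budish, Che, Kojima and Milgrom (2013) kept the true capacities for additive students, but their envy-freeness is a property of a lottery. He, Miralles, Pycia and Yan (2018) introduced prices that depend on priorities, for lotteries over single seats. Kornbluth and Kushnir (2024) used such prices for course allocation, again with a market-clearing error.

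For additive valuations and unconstrained bundles, Caragiannis et al. (2019) proved that maximizing Nash welfare gives EF1 and Pareto optimality. Barman, Krishnamurthy and Vaish (2018) strengthened the latter to *fractional* Pareto optimality (fPO), and Mahara (2026) proved the analogue for chores. These results do not extend to all submodular valuations (Mackenzie and Suzuki, 2026; Chandramouleeswaran and Nimbhorkar, 2026).

Less is known under constraints. Cookson, Ebadian and Shah (2025) proved that under a matroid constraint, Nash welfare gives Pareto optimality and EF1 up to a factor 1/2. This covers course allocation with a common quota and is, to our knowledge, the best exactly feasible guarantee known there. Shoshan, Hazon and Segal-Halevi (2023) treated two agents under category constraints.

The closest work concerns *balanced* allocations, whose bundle sizes differ by at most one. Kawase and Mahara (2026) found balanced EF1 and fPO allocations of goods in two special cases. Cookson, Shah and Verma (2026) proved their existence for all additive valuations. For category constraints they remove one good *per category*, which gives nothing when each course is a category. They ask whether one good suffices (their Open Question 2), and whether the balanced result holds for chores (their Open Question 4).

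Our method has a parallel in two-sided matching. In the *matching games* of Garrido-Lucero and Laraki (2020), the payoffs of a matched pair are the outcome of a game between its members and need not be transferable. They reach an approximately stable allocation by deferred acceptance with competitions, in the line of Kelso and Crawford (1982) and Demange, Gale and Sotomayor (1986). They then obtain exact stability by compactness.

### 1.2 Contributions

Consider a university that wants to respect its room sizes, favor majors over non-majors, treat students with equal claims fairly, and leave no gains from trade. We show that these goals are compatible for additive students.

1. Every course allocation problem has a feasible allocation that is EF1 and fPO (Corollary 6). Quotas may differ across students. This replaces the factor 1/2 by 1 and answers Open Question 2 positively when each category consists of copies of one good.
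2. With arbitrary weak priorities, some feasible allocation is stable, and is EF1 and fPO subject to the priorities (Theorem 5).
3. Every additive chore division problem has a balanced allocation that is EF1 and fPO (Theorem 7). This settles Open Question 4.

We let each student and course play a game over a payment in artificial money. The course cares about priority first and payment second. The student weighs her value for the course against the payment, at an exchange rate that is itself endogenous. Competition clears the courses at any exchange rates. We then choose the rates so that all students meet the same budget, measured in a way that survives rounding.

Several ingredients are borrowed. Fixed points over welfare weights go back to Negishi (1960) and are used for indivisible items by Mahara (2026) and by Cookson, Shah and Verma (2026). The latter also compare bundles through an interlacing of prices, and our budget is an idea of the same kind. Budgets up to one item are due to Barman, Krishnamurthy and Vaish (2018). Rounding along a sorted list is due to Shmoys and Tardos (1993) and Budish et al. (2013). The form of our priority-dependent prices and of constrained efficiency follows He et al. (2018) and Kornbluth and Kushnir (2024). The only results used without proof are Brouwer's theorem and the integrality of network flows.

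Section 2 introduces course matching games and proves the existence theorem. Section 3 applies it to course allocation and Section 4 to chores. Section 5 concludes.

## 2 Course matching games

Let $N$ be a finite set of students and $C$ a finite set of courses. Course $g$ has an integer capacity $q_g\ge0$. Student $i$ has an integer quota $k_i\ge1$ and her own finite set $E_i$ of **applications**. Application $e$ is addressed to a course $\gamma(e)$. Her fractional schedules form the polytope

$$K_i=\Big\{x_i\in[0,1]^{E_i}:\ \sum_{e\in E_i}x_e\le k_i\Big\}.$$

We identify subsets of $E_i$ with their indicator vectors. Given $x\in\prod_iK_i$, the **enrollment** of $g$ is $x(g)=\sum_{e:\gamma(e)=g}x_e$.

Fix $W,T>0$. Each student has a **weight** $w_i\in[0,W]$, and each course has a **cutoff** $t_g\in[0,T]$.

**Definition 1.** A **course matching game** specifies, for every student $i$ and every $e\in E_i$:

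- a **payoff** $a_e(w_i,t_{\gamma(e)})$, which is continuous, nonincreasing in the cutoff, and at most $0$ when the cutoff is $T$;
- a **tag** $z_e(t)\ge0$, which is continuous in $t\in[0,T]^C$.

The cutoff is the payoff that a course demands for a seat. The function $a_e$ is the most that the student can keep while meeting this demand, so it describes the frontier of the game played by the pair. The tag is what the seat counts against her budget.

**Definition 2.** A pair $(x,t)$ is a **stable outcome** for $w$ if:

- (S1) each $x_i$ maximizes $\sum_{e\in E_i}a_e(w_i,t_{\gamma(e)})\,x_e$ over $K_i$;
- (S2) $x(g)\le q_g$ for every $g$, with equality whenever $t_g>0$.

For a set $X_i\subseteq E_i$, let $z^-(X_i)$ be the sum of its tags after deleting a largest one. Let $z^+(X_i)$ be the sum of its $\min\{|X_i|,k_i-1\}$ largest tags. Both are $0$ for the empty set.

**Example 1.** Two students with quota 2 apply to four one-seat courses $g_1,\dots,g_4$. Their values are $v_1=(10,9,8,1)$ and $v_2=(10,4,2,1)$. The payoffs are $w_iv_{ig}-t_g$ and the tags are $t_g$. Take $w=(1/3,1/3)$ and $t=(2,1,1,0)$. Then $X_1=\{g_2,g_3\}$ and $X_2=\{g_1,g_4\}$ form a stable outcome. The pair $(z^-,z^+)$ is $(1,1)$ for student 1 and $(0,2)$ for student 2, so the budget $1$ lies in both intervals. ∎

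A common budget of this kind can always be arranged.

**Theorem 1.** *Every course matching game has weights $w$ and an integral stable outcome $(X,t)$ for $w$ such that, for every student $i$:*

- *(B1) if $w_i>0$, then $z^-(X_i)\le1$;*
- *(B2) if $w_i<W$, then $z^+(X_i)\ge1$.*

The proof has three steps.

1. A smoothed competition produces approximately stable outcomes that depend continuously on $w$.
2. We choose the weights by a fixed point and let the smoothing vanish.
3. We round the resulting fractional outcome.

### 2.1 Deferred acceptance with smoothed competitions

Fix $\varepsilon\in(0,1)$. The **proposal** of student $i$ at $(w,t)$ is the maximizer over $K_i$ of

$$\sum_{e\in E_i}\Big(a_ex_e-\frac{\varepsilon}{2}x_e^2\Big).$$

It is the Euclidean projection of $(a_e/\varepsilon)_{e\in E_i}$ onto $K_i$, so it is unique and continuous in $(w,t)$. The optimality conditions give

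$$x_e=\min\Big\{1,\max\Big\{0,\frac{a_e-\lambda}{\varepsilon}\Big\}\Big\},\tag{1}$$

where $\lambda\ge0$, and the coordinates sum to $k_i$ if $\lambda>0$.

Let $d_g(t)=x(g)-q_g-\varepsilon t_g$, where $x$ is the profile of proposals. Cutoffs are **$\varepsilon$-clearing** if $d_g(t)\le0$ for all $g$, with equality whenever $t_g>0$.

> **Algorithm 1.** Start from $t=0$ and visit the courses in cyclic order. At course $g$:
>> *Proposal phase.* All students submit their proposals at $(w,t)$.
>
> *Competition phase.* If $d_g(t)>0$, raise $t_g$ to the first value at which $d_g=0$.

That value exists by continuity, since at $t_g=T$ nobody proposes to $g$ and $d_g<0$.

**Remark 1.** The quadratic term and the extra capacity $\varepsilon t_g$ play a role similar to the $\varepsilon$-increments of Garrido-Lucero and Laraki. They make the outcome continuous in $w$, and both disappear in the limit.

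**Lemma 2.** *Fix $w$ and $S\subseteq C$. Suppose $t_g\ge t'_g$ for $g\in S$ and $t_g\le t'_g$ for $g\notin S$. Then the total mass proposed to $S$ at $t$ is at most the mass proposed to $S$ at $t'$.*

*Proof.* Fix a student, with multipliers $\lambda$ and $\lambda'$ in (1). Compared with $t'$, her payoffs at $t$ are weakly lower on applications to $S$ and weakly higher on the others.

If $\lambda\ge\lambda'$, each application to $S$ receives weakly less at $t$. If $\lambda<\lambda'$, each application outside $S$ receives weakly more at $t$. In that case $\lambda'>0$, so her total is $k_i$ at $t'$ and at most $k_i$ at $t$. Her mass on $S$ is again weakly smaller at $t$. ∎

**Lemma 3.** *For every $w$, Algorithm 1 converges to the unique $\varepsilon$-clearing vector $t^\varepsilon(w)$. This vector is continuous in $w$.*

*Proof.* The cutoffs are nondecreasing and bounded, so they converge to some $t$. After each visit to $g$ we have $d_g\le0$, hence $d_g(t)\le0$.

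A raise of $t_g$ ends with $d_g=0$. By Lemma 2 with $S=\{g\}$, raises at other courses cannot decrease $d_g$. Thus $d_g\ge0$ from the first raise of $t_g$ onward, and $d_g(t)=0$ whenever $t_g>0$.

Let $t$ and $t'$ both be $\varepsilon$-clearing, and suppose that $S=\{g:t_g>t'_g\}$ is nonempty. The mass proposed to $S$ at $t$ equals $\sum_{g\in S}(q_g+\varepsilon t_g)$. The mass at $t'$ is at most $\sum_{g\in S}(q_g+\varepsilon t'_g)$, which is smaller. This contradicts Lemma 2. Hence $t\le t'$, and by symmetry $t=t'$.

Finally, the conditions $d_g\le0$ and $t_gd_g=0$ are closed in $(w,t)$. A function into a compact set with a closed graph is continuous. ∎

### 2.2 Endogenous weights

For a fractional outcome $(x,t)$ and $\tau\ge0$, define

$$F_i(\tau)=\sum_{e\in E_i:\ z_e(t)>\tau}x_e .$$

The usual spending of student $i$ is $\int F_i$. Equalizing it would not be enough, because rounding can move it up for one student and down for another. We equalize a rounded-down version instead. All integrals below run over $[0,Z]$, where $Z$ bounds all tags, and $s^+=\max\{s,0\}$.

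**Lemma 4.** *There are weights $w$ and a stable outcome $(x,t)$ for $w$ such that, for every $i$,*

$$w_i>0\ \Longrightarrow\ \int\big(\lceil F_i(\tau)\rceil-1\big)^+\,d\tau\le1,\tag{2}$$

$$w_i<W\ \Longrightarrow\ \int\min\{\lfloor F_i(\tau)\rfloor,\,k_i-1\}\,d\tau\ge1.\tag{3}$$

*Proof.* Let $h_\varepsilon(s)=\varepsilon^{-1}\int_s^{s+\varepsilon}\lfloor u\rfloor\,du$. This function is continuous and satisfies $\lfloor s\rfloor\le h_\varepsilon(s)\le\lfloor s+\varepsilon\rfloor$. Using the cutoffs $t^\varepsilon(w)$ and the proposals at those cutoffs, set

$$B_i^\varepsilon(w)=\int\min\{h_\varepsilon(F_i(\tau)),\,k_i-1\}\,d\tau .$$

When proposals and tags converge, $F_i(\tau)$ converges for every $\tau$ other than the finitely many limit tags. By Lemma 3 and bounded convergence, $B_i^\varepsilon$ is continuous.

Brouwer's theorem gives a fixed point $w^\varepsilon\in[0,W]^N$ of the map

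$$w_i\mapsto\min\{W,\max\{0,\,w_i+1-B_i^\varepsilon(w)\}\}.$$

At this point, $w_i^\varepsilon>0$ implies $B_i^\varepsilon\le1$, and $w_i^\varepsilon<W$ implies $B_i^\varepsilon\ge1$.

Let $\varepsilon\to0$ along a sequence on which the weights, cutoffs and proposals converge, with limit $(w,t,x)$. The quadratic terms vanish uniformly, which gives (S1). The terms $\varepsilon t_g$ vanish as well, and a cutoff that is positive in the limit is eventually positive. This gives (S2).

Fix $i$ and a number $\tau$ that is not a limit tag. Write $F^\varepsilon$ and $F$ for the values of $F_i(\tau)$ along the sequence and at the limit, so that $F^\varepsilon\to F$. Since $\lceil F\rceil-1<F<\lfloor F\rfloor+1$, for all small $\varepsilon$ we have

$$\lceil F\rceil-1\le\lfloor F^\varepsilon\rfloor\le h_\varepsilon(F^\varepsilon)\le\lfloor F^\varepsilon+\varepsilon\rfloor\le\lfloor F\rfloor .$$

Moreover, $h_\varepsilon(F^\varepsilon)\ge0$ and $\lceil F\rceil-1\le k_i-1$. So the integrand of $B_i^\varepsilon$ eventually lies between the integrands of (2) and (3).

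If $w_i>0$, then eventually $B_i^\varepsilon\le1$, and Fatou's lemma gives (2). If $w_i<W$, then eventually $B_i^\varepsilon\ge1$, and the reverse Fatou lemma for bounded functions gives (3). ∎

### 2.3 Integral outcomes

*Proof of Theorem 1.* Take $(w,x,t)$ from Lemma 4. List the applications of each student $i$ as $e_1,\dots,e_r$ in nonincreasing order of tags. Build a network with the following arcs and flows:

- a path from the source through nodes $(i,r),(i,r-1),\dots,(i,1)$, where the arc entering $(i,s)$ carries $x_{e_1}+\dots+x_{e_s}$;
- an arc from $(i,s)$ to course $\gamma(e_s)$, carrying $x_{e_s}$;
- an arc from each course $g$ to the sink, carrying $x(g)$.

This is a flow. By flow integrality, there is an integral flow whose value on every arc is the floor or the ceiling of the given value. Let $X_i$ be the set of applications of $i$ that carry one unit.

Arcs with integer values keep them, and integer upper bounds are preserved. Hence (S2) holds for $X$. Likewise $X_i\in K_i$, and every inequality of $K_i$ that is tight at $x_i$ is tight at $X_i$. So $X_i$ belongs to the smallest face of $K_i$ containing $x_i$. Every point of that face is optimal, which gives (S1).

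Let $n_i(\tau)$ be the number of applications in $X_i$ with tag above $\tau$. The applications with tag above $\tau$ form a prefix of the list, so

$$\lfloor F_i(\tau)\rfloor\le n_i(\tau)\le\lceil F_i(\tau)\rceil .$$

Finally,

$$z^-(X_i)=\int(n_i(\tau)-1)^+\,d\tau,\qquad z^+(X_i)=\int\min\{n_i(\tau),k_i-1\}\,d\tau .$$

Thus (2) implies (B1), and (3) implies (B2). ∎

## 3 Course allocation

Student $i$ now has a real value $v_{ig}\ge0$ for each course. We write $v_i(S)=\sum_{g\in S}v_{ig}$. Her utility for a set $S$ of courses is

$$V_i(S)=\max\{v_i(S'):S'\subseteq S,\ |S'|\le k_i\}.$$

Course $g$ gives her a **priority** $\pi_{ig}\in\{0,\dots,L\}$, with higher numbers preferred.

An **allocation** gives each student a set $X_i$ of at most $k_i$ courses and admits at most $q_g$ students to each course $g$. A **fractional allocation** is a matrix $y\in[0,1]^{N\times C}$ with $\sum_gy_{ig}\le k_i$ and $\sum_iy_{ig}\le q_g$. It gives student $i$ utility $\sum_gv_{ig}y_{ig}$.

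**Definition 3.** Let $X$ be an allocation.

1. $X$ is **stable** if there is no pair $(i,g)$ such that $V_i(X_i\cup\{g\})>V_i(X_i)$ and $g$ either has an empty seat or admits a student of lower priority than $i$.
2. $X$ is **EF1 subject to priorities** if every nonempty $X_j$ contains a course $g_j$ such that, for all $i$,
$$V_i(X_i)\ge V_i\big(\{g\in X_j\setminus\{g_j\}:\pi_{ig}\ge\pi_{jg}\}\big).$$
3. $X$ is **fPO subject to priorities** if no fractional allocation $y$ makes every student weakly better off and some student strictly better off while satisfying
$$\sum_{i:\pi_{ig}\ge\ell}y_{ig}\ \ge\ |\{i:\pi_{ig}\ge\ell,\ g\in X_i\}|\qquad\text{for all }g\in C,\ 1\le\ell\le L.\tag{4}$$

Condition (4) says that no course loses high-priority students. When $L=0$, it is vacuous, and the last two notions are ordinary EF1 and fPO.

**Theorem 5.** *Every course allocation problem has an allocation that is stable, EF1 subject to priorities and fPO subject to priorities.*

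**Corollary 6.** *Without priorities, every course allocation problem has an allocation that is EF1 and fPO.*

*Proof of Theorem 5.* Choose $W>0$ so that $W|v_i(S)-v_i(S')|>1$ whenever $v_i(S)\ne v_i(S')$. Choose $P>W\max_{i,g}v_{ig}$ and put $T=(L+1)P$. Each student has one application to each course.

The pair $(i,g)$ agrees on a payment $p\ge0$. It gives the student $w_iv_{ig}-p$ and the course $P\pi_{ig}+p$. The least payment that meets the cutoff $t_g$ is

$$p_{ig}=(t_g-P\pi_{ig})^+ .$$

We therefore take $w_iv_{ig}-p_{ig}$ as the payoff and $p_{ig}$ as the tag. At $t_g=T$ we have $p_{ig}\ge P$, so Definition 1 is satisfied.

Let $(w,X,t)$ be given by Theorem 1, and write $p_i(S)=\sum_{g\in S}p_{ig}$. By (S2), $X$ is an allocation. By (S1),

$$w_i\big(v_i(S)-v_i(X_i)\big)\le p_i(S)-p_i(X_i)\qquad\text{whenever }|S|\le k_i.\tag{5}$$

The same inequality holds for fractional schedules.

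Taking $S=X_i\setminus\{g\}$ in (5) shows that $p_{ig}\le w_iv_{ig}<P$ for every $g\in X_i$. If $w_i=0$, all tags in $X_i$ would vanish, contradicting (B2). Hence all weights are positive.

*Stability.* If $g$ has an empty seat, then $t_g=0$. If $g$ admits a student $j$ with $\pi_{jg}<\pi_{ig}$, then $p_{jg}<P$ gives $t_g<P(\pi_{jg}+1)\le P\pi_{ig}$. In both cases $p_{ig}=0$. Every $S\subseteq X_i\cup\{g\}$ then has $p_i(S)\le p_i(X_i)$, so (5) yields $V_i(X_i\cup\{g\})\le V_i(X_i)$.

*Fairness.* We first show that

$$p_i(S)\le1\ \Longrightarrow\ V_i(S)\le V_i(X_i).\tag{6}$$

Prices are nonnegative, so we may assume $|S|\le k_i$. If $w_i<W$, then (B2) gives $p_i(X_i)\ge1$, and the right side of (5) is at most $0$. If $w_i=W$, the right side is at most $1$, and the choice of $W$ forces $v_i(S)\le v_i(X_i)$. This proves (6).

Now let $g_j\in X_j$ maximize $p_{jg}$. By (B1), $p_j(X_j\setminus\{g_j\})\le1$. Since $\pi_{ig}\ge\pi_{jg}$ implies $p_{ig}\le p_{jg}$, the set in Definition 3.2 costs student $i$ at most $1$. The claim follows from (6).

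*Efficiency.* Suppose that $y$ is a Pareto improvement satisfying (4). Summing (5) over the students, and using $w_i>0$, gives

$$\sum_{i,g}p_{ig}y_{ig}>\sum_ip_i(X_i).\tag{7}$$

Fix a course $g$. Put $r_\ell=(t_g-P\ell)^+$ and $Y_\ell=\sum_{i:\pi_{ig}\ge\ell}y_{ig}$. Its revenue under $y$ is

$$\sum_ip_{ig}y_{ig}=r_0Y_0-\sum_{\ell=1}^L(r_{\ell-1}-r_\ell)\,Y_\ell .$$

The same formula gives its revenue under $X$. If $r_0>0$, the course is full under $X$, so the first term is no larger under $y$. The coefficients $r_{\ell-1}-r_\ell$ are nonnegative, so by (4) the subtracted sum is no smaller under $y$. Thus no course earns more under $y$, which contradicts (7). ∎

**Example 1 (continued).** A draft in the order $1,2,2,1$ gives utilities $(11,6)$. It is dominated by the outcome found above, which gives $(17,11)$ and is EF1 and fPO.

Suppose instead that student 1 has higher priority in every course. Stability then forces $X_1=\{g_1,g_2\}$. Student 2 obtains at most $3$, and she values each course in $X_1$ at $4$ or more. So the reference to priorities in Definition 3.2 cannot be dropped. ∎

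**Remark 2.** Empty seats have price zero. Giving them to students with spare quota who are not yet in the course preserves (S1), (S2), (B1) and (B2), and hence all the conclusions. In particular, if quotas do not bind and $q_g\le|N|$ for all $g$, every seat can be allocated.

**Remark 3.** A student may be given several applications to the same course, with nonincreasing values. The proof goes through with sets of applications in place of sets of courses. Corollary 6 therefore also holds for goods with identical copies and separable concave valuations, with or without quotas.

## 4 Balanced chores

There are $n$ agents and $m$ chores, with additive costs $c_{ig}\ge0$. An allocation, integral or fractional, is **balanced** if it assigns every chore completely and gives each agent between $\lfloor m/n\rfloor$ and $\lceil m/n\rceil$ chores in total.

A balanced allocation $A$ is **fPO** if no balanced fractional allocation Pareto dominates it. It is **EF1** if, for all $i\ne j$ with $A_i\ne\emptyset$, some $h\in A_i$ satisfies $c_i(A_i\setminus\{h\})\le c_i(A_j)$.

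**Theorem 7.** *Every additive chore division problem has a balanced allocation that is EF1 and fPO.*

When $n$ does not divide $m$, the agents with fewer chores will hold a seat in an artificial course, a day off. Two agents may both hold it, and its tag must be chosen with this in mind.

*Proof.* Let $k=\lceil m/n\rceil$. If $k\le1$, every balanced allocation is EF1. By flow integrality, one of them minimizes total cost over all balanced fractional allocations, and it is fPO. Assume $k\ge2$.

*The game.* Each chore is a course of capacity $1$. The day off $D$ has capacity $nk-m<n$ and cost $c_{iD}=0$. Each agent has quota $k$, one application to $D$ and two applications to each chore.

Choose $W>0$ so that $W|c_i(S)-c_i(S')|>1$ whenever $c_i(S)\ne c_i(S')$. Choose $M>nkW\max_{i,g}c_{ig}$ and put $T=M$. An application of $i$ to $g$ has payoff $M-w_ic_{ig}-t_g$.

Let $\rho$ be the smallest cutoff of a chore, and set $s_g=t_g-\rho$ for every course, including $D$. Applications to a chore $g$ have tag $z_g=s_g$. Applications to $D$ have tag

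$$z_D=\max\{s_D,\beta\},\qquad\text{where }\beta=\frac1{k-1}\text{ if }k\ge3,\quad\beta=0\text{ if }k=2 .$$

Let $(w,X,t)$ be given by Theorem 1. No agent holds two seats in one course, so we regard each $X_i$ as a set of courses. Put $A_i=X_i\setminus\{D\}$.

*Balance.* Summing (S1) and using (S2) shows that $X$ maximizes $\sum_{i,g}(M-w_ic_{ig})y_{ig}$ over all fractional profiles that respect the capacities.

A balanced fractional allocation extends to such a profile by giving each agent the amount of $D$ that completes her quota. By the choice of $M$, its objective value exceeds $(nk-1)M$. Hence $X$ fills all $nk$ seats and $|X_i|=k$ for every $i$. It follows that $A$ is balanced and minimizes $\sum_iw_ic_i$ over all balanced fractional allocations.

*Efficiency.* An agent can replace any application she holds by one she does not hold. She always has an unused application to each chore. So (S1) gives

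$$w_ic_{ig}+s_g\le w_ic_{ig'}+s_{g'}\qquad\text{for }g\in X_i,\tag{8}$$

whenever $g'$ is a chore, or $g'=D\notin X_i$. In particular,

$$D\notin X_i\ \Longrightarrow\ s_g\le s_D\ \text{ for all }g\in X_i.\tag{9}$$

Some agent does not hold $D$, so $s_D\ge0$. Thus $0\le s\le z$.

Suppose that $w_i=0$. Applying (8) with a chore $g'$ of cutoff $\rho$ gives $s_g=0$ for all $g\in X_i$. Then $z^+(X_i)\le\beta<1$, contradicting (B2). All weights are therefore positive, and $A$ is fPO.

*Fairness.* Fix $i\ne j$. For a chore $h\in X_i$ and any $g\in X_j$, put $S=X_i\setminus\{h\}$ and $R=X_j\setminus\{g\}$. The sets $S\setminus R$ and $R\setminus S$ have the same size. Since $h\neq D$, the second is disjoint from $X_i$. Pairing their elements and summing (8) gives

$$w_i\big(c_i(S)-c_i(R)\big)\le s(R)-s(S).\tag{10}$$

As $c_i(R)\le c_i(A_j)$, it suffices to choose $h$ and $g$ with $c_i(S)\le c_i(R)$.

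By (B1), we can choose $g$ with $z(R)\le1$. If $w_i=W$, take any chore $h\in X_i$. The right side of (10) is at most $1$, and the choice of $W$ concludes.

Assume $w_i<W$. If $k=2$ and $D\in X_i$, agent $i$ has a single chore and EF1 is immediate. Otherwise, some chore $h$ gives $z(S)\ge1$. If a chore has the smallest tag in $X_i$, this is (B2). If $D$ has the smallest tag, then $k\ge3$ and all tags in $X_i$ are at least $\beta$, so any $k-1$ of them sum to at least $1$.

We now show that $g$ can be chosen with $s(R)\le s(S)$, which by (10) completes the proof. There are three cases.

**Case 1.** $D\notin S$ or $z_D=s_D$. Then $s(S)=z(S)\ge1\ge z(R)\ge s(R)$.

In the remaining cases, $D\in S$ and $s_D<\beta=z_D$. Hence $k\ge3$ and $s(S)\ge1-\beta+s_D$.

**Case 2.** $D\notin X_j$. By (9),

$$s(R)\le(k-1)s_D\le(k-2)\beta+s_D=1-\beta+s_D .$$

**Case 3.** $D\in X_j$. We can take $g$ to be a chore and still have $z(R)\le1$. If a chore has the largest tag in $X_j$, this is (B1). If $D$ has the largest tag, all tags in $X_j$ are at most $\beta$, so any $k-1$ of them sum to at most $1$. Now $D\in R$, and

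$$s(R)=z(R)-\beta+s_D\le1-\beta+s_D .\qquad∎$$

**Remark 4.** If $n$ divides $m$, nobody holds $D$. The proof then gives, for all $i\ne j$, items $h\in A_i$ and $g\in A_j$ with $c_i(A_i\setminus\{h\})\le c_i(A_j\setminus\{g\})$. Adding a constant to all costs affects neither this inequality nor fPO. So any mixture of goods and chores has an fPO allocation into equal-size bundles in which envy disappears after removing one item from each of the two bundles.

## 5 Conclusions

For additive students with quotas, EF1 and fractional Pareto optimality require no adjustment of capacities, and their priority-constrained versions are compatible with stability. The same existence theorem settles balanced chore division. In both cases, competition within a matching game sets the cutoffs, and the weights place all agents on one budget that survives rounding.

Our results concern existence. The weights come from Brouwer's theorem, and we claim neither a polynomial-time algorithm nor an incentive guarantee.

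The rounding step uses the fact that a student's quota and her price-sorted prefixes form a nested family. Timetable conflicts between different courses break this structure, so our argument does not cover general category constraints. It would be interesting to know which timetables preserve the result, and whether a lottery over our allocations can be made strategy-proof in large markets.
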